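\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathscr D}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\vv}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}

\title{\bf Kinetic Fokker--Planck Equations under a Lower Curvature Bound: Heat Kernel Estimates and Harnack Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two-sided heat kernel estimates, a parabolic Harnack inequality of Li--Yau type, and Harnack inequalities with every power, for kinetic Fokker--Planck equations whose potential has Hessian bounded from below. No upper bound on the Hessian is assumed, all constants are universal, and the dimension enters the exponents linearly. This dependence is optimal: under convexity alone, the dimension-free Harnack inequality and the uniform gradient estimate are false. As an application, for strongly convex potentials the transition density converges pointwise at the accelerated rate, with a prefactor that depends only on the dimension and the energy.
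\end{abstract}

\section{Introduction}

For the elliptic operator $\Delta-\nabla U\cdot\nabla$, a lower bound on $\nabla^2U$ is all that is needed to compare the semigroup at two points. This is the content of Wang's Harnack inequality \cite{W97}. Likewise, the parabolic Harnack inequality and the Gaussian estimates of Li and Yau \cite{LY} use only the dimension and a lower bound on the Ricci curvature. The size of the curvature from above plays no role.

The known pointwise estimates for kinetic equations are of a different nature. Following Zhang's derivative formula \cite{Zhang}, Guillin and Wang \cite{GW} built a coupling by change of measure and obtained dimension-free Harnack inequalities for Lipschitz forces. If the Hessian is unbounded, their inequality with a power requires either slow growth of the Hessian, or an additional Lyapunov condition and two nearby points. The method was developed in \cite{WZ,W17} and, more recently, in \cite{ACZ,HN}. Since the control has to cancel the difference of two forces, the resulting bounds depend on the size of the Hessian. The constants in the Gaussian estimates of \cite{DM} depend on the Lipschitz norm of the force. Those of the De Giorgi--Nash theory \cite{GIMV,DN} depend on the size of any lower order terms, and on the dimension in an unspecified way.

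For estimates integrated against the invariant measure, the situation has changed since Villani's memoir \cite{Vil}. Convergence rates that use only convexity and a functional inequality were obtained by Cao, Lu and Wang \cite{CLW} in $L^2$ and by Lu \cite{Lu} in entropy. Li and Lu proved hypercontractivity \cite{LL} and a space-time HWI inequality for semiconvex potentials \cite{LL2}. These results require an initial law of finite entropy, so they do not apply to a single starting point.

The purpose of this paper is to obtain the pointwise theory under a lower Hessian bound alone. To our knowledge, no pointwise kernel estimate or Harnack inequality was known to hold uniformly over convex potentials. We do not couple two trajectories. Instead we compare the process, at each time scale, with a Gibbs measure adapted to that scale. The hypercontractivity theorem of \cite{LL}, applied on all dyadic scales, bounds the entropy of the process started at a point. A control built from an auxiliary Gaussian variable then steers the process exactly to the Gibbs measure. This gives a form of Nash's $G$-bound \cite{Nash} that is linear in the dimension.

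Let us describe the framework. Let $D\subset\R^d$ be open and convex, $E=D\times\R^d$, and let $B_t$ be a $d$-dimensional Brownian motion. We consider
\begin{equation}\label{SDE}
\begin{cases}\dd X_t=Y_t\,\dd t,\\
\dd Y_t=\{-\nabla V(X_t)+b(X_t)-\gamma Y_t\}\,\dd t+\sqrt2\,\dd B_t,\end{cases}
\end{equation}
where $V$ is convex, $b$ has linear growth and $\gamma\in\R$. The field $b$ need not be a gradient, and no invariant measure is assumed. We write $Z_t=(X_t,Y_t)$, $z=(x,y)$ and $\bar z=(x,-y)$. The generator is
$$L=y\cdot\nabla_x+\{-\nabla V(x)+b(x)-\gamma y\}\cdot\nabla_y+\Delta_y .$$
The semigroup is $P_t$, and $p_t(z,w)$ is its density with respect to Lebesgue measure. \emph{Throughout, $C$ and $c$ are positive universal constants.} They may change from line to line, but they depend on nothing, and in particular not on $d$, $D$, $V$, $b$ or $\gamma$.

Our running example is the Langevin equation, in which $-\nabla V+b=-\nabla U$. Suppose first that $U$ is convex with minimum $U(0)=0$, and put
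$$H_t(x,y)=\frac{U(x)+|y|^2/2}{t}+\frac{|x|^2}{2t^3},\qquad \omega_t=\int_E\e^{-H_t(w)}\dd w .$$
Theorem \ref{TK} states that for $|\gamma|t\le1$,
\begin{equation}\label{I1}
\frac1{\omega_t}\,\e^{-C\{d+H_t(z)+H_t(w)\}}\le p_t(z,w)\le\frac1{\omega_t}\,\e^{C\{d+H_t(z)\}-cH_t(w)} .
\end{equation}
Thus $H_t$ takes the place of the squared distance divided by time, and $\omega_t$ that of the volume of a ball. Suppose next only that $\nabla^2U\ge-K$, and put
\begin{equation}\label{Phi}
\Phi_t(z,z')=\frac{|x-x'|^2}{t^3}+\frac{|y|^2+|y'|^2}{t}+t\big(|\nabla U(x)|^2+|\nabla U(x')|^2\big).
\end{equation}
Corollary \ref{CH} states that for $f\ge0$, $\alpha>1$ and $(|\gamma|\vee\sqrt K)\,t\le1$,
\begin{equation}\label{I2}
(P_tf(z))^\alpha\le P_tf^\alpha(z')\exp\Big[Cd+C\Big(\frac{\alpha}{\alpha-1}\Big)^{C}\Phi_t(z,z')\Big].
\end{equation}
It also gives a parabolic Harnack inequality. In contrast with the elliptic case, the term $Cd$ in \eqref{I2} cannot be replaced by $o(d)$, even for convex $U$ and particles starting at rest (Proposition \ref{PS}).

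Section 2 contains the entropy estimates, Section 3 the heat kernel estimates, and Section 4 the Harnack inequalities, their sharpness and the application to convergence.

\section{Entropy estimates}

We first recall the theorem of Li and Lu. It is the only recent result used in our proofs.

\begin{thm}[\cite{LL}]\label{TLL}
There is a universal constant $T_*\ge1$ with the following property. Let $\vv,\theta>0$, and let $U\in C^\infty(\R^d)$ have bounded Hessian with $\nabla^2U\ge\vv^{-2}$. Let $R_t$ be the semigroup of
\begin{equation}\label{REF}
\dd X_t=Y_t\,\dd t,\qquad \dd Y_t=-\{\nabla U(X_t)+\vv^{-1}Y_t\}\,\dd t+\sqrt{2\theta/\vv}\,\dd B_t ,
\end{equation}
and let $\nu\propto\e^{-(U(x)+|y|^2/2)/\theta}\dd x\dd y$ be its invariant probability measure. Then
$$\|R_{\vv T_*}f\|_{L^{1+3(q-1)}(\nu)}\le\|f\|_{L^q(\nu)},\qquad q>1 .$$
\end{thm}

More precisely, take $\vv=\theta=1$. In \cite{LL}, $U$ is any smooth convex function with $|\nabla^2U|\le C_U(1+|\nabla U|)$ whose Gibbs measure has log-Sobolev constant $1$. It is proved there that, for universal constants $\tau>0$ and $a>1$, the adjoint of $R_\tau$ is a contraction from $L^q(\nu)$ to $L^{1+a(q-1)}(\nu)$ for all $q>1$. The adjoint is conjugate to $R_\tau$ by $z\mapsto\bar z$. Theorem \ref{TLL} follows from the Bakry--\'Emery criterion, iteration, and the change of units $(t/\vv,\,x/(\vv\sqrt\theta),\,y/\sqrt\theta)$.

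Our standing assumption is the following.

\paragraph{(A)} \emph{$0\in D$. The function $V\in C^1(D)$ is convex, $\nabla V$ is locally Lipschitz, $V\ge V(0)=0$, and $V$ tends to $\infty$ at every point of $\partial D$. The map $b:\R^d\to\R^d$ is locally Lipschitz, and $|b(x)|\le\beta+K|x|$ for some $\beta,K\ge0$.}

\medskip
Set $V=\infty$ outside $D$ and $t_0=1/(|\gamma|\vee\sqrt K)\in(0,\infty]$. For $t>0$ define
$$H_t(z)=\frac{V(x)+|y|^2/2}{t}+\frac{|x|^2}{2t^3},\quad \omega_t=\int\e^{-H_t},\quad \mu_t=\frac{\e^{-H_t(z)}}{\omega_t}\,\dd z,\quad N_t=d+t\beta^2 .$$
We identify a measure with its Lebesgue density. Let $\D$ be the class of strictly positive smooth functions on $\R^{2d}$ that are constant outside a compact set. The relative entropy of two probability measures satisfies
\begin{equation}\label{DV}
m(\phi)\le\Ent(m|\nu)+\log\nu(\e^\phi),\qquad \Ent(m|\nu)=\sup_{g\in\D}\{m(\log g)-\log\nu(g)\}.
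\end{equation}

Convexity gives $H_t(\theta z)\le\theta H_t(z)$ for $\theta\in(0,1]$. Hence, for $0<s\le t$,
\begin{equation}\label{G1}
\frac ts H_t\le H_s\le\Big(\frac ts\Big)^3H_t,\qquad \mu_t(\e^{(1-\theta)H_t})\le\theta^{-2d},\qquad \omega_s\le\omega_t\le\Big(\frac ts\Big)^{6d}\omega_s .
\end{equation}
For the last inequality, apply the same dilation argument to $(t/s)^3H_t$ with $\theta=(s/t)^3$. Using \eqref{DV} with $\phi=H_t/2$, we also get
\begin{equation}\label{G2}
\mu_s\le(t/s)^{6d}\mu_t,\qquad m(H_t)\le2\Ent(m|\mu_t)+3d .
\end{equation}
Next, $LH_s=d/s+\langle y,b-\gamma y\rangle/s+\langle x,y\rangle/s^3$, while $|x||y|\le s^2H_s$ and $|y|^2\le2sH_s$. Therefore
\begin{equation}\label{LH}
\Big|LH_s-\frac ds\Big|\le\frac5sH_s+\frac{\beta^2}2,\qquad |\nabla_yH_s|^2\le\frac2sH_s,\qquad s\le t_0 .
\end{equation}
Since $H_s$ has compact level sets in $E$, the solution of \eqref{SDE} does not explode.

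In this section we also make a qualitative assumption, which Lemma \ref{LA} will remove.

\paragraph{(R)} \emph{$D=\R^d$, and $\nabla V$ and $b$ are smooth with bounded derivatives of all positive orders.}

\medskip
Fix $t>0$, $z\in\R^{2d}$ and $f\in\D$. Let $Z$ start at $z$, and put
$$\Q=\frac{f(Z_t)}{P_tf(z)}\,\PP,\qquad Q_s=\text{the law of $Z_s$ under $\Q$},\qquad I(s)=\Ent(Q_s|P_s(z,\cdot)).$$
The density of $\Q$ on $\mathscr F_s$ is $P_{t-s}f(Z_s)/P_tf(z)$, which is a function of $Z_s$. By Girsanov's theorem, under $\Q$ the process solves \eqref{SDE} with the additional bounded drift $u_r=2\nabla_y\log P_{t-r}f(Z_r)$. This is F\"ollmer's drift \cite{Fol}. We have
\begin{equation}\label{Is}
I(s)=\E_\Q\log\frac{P_{t-s}f(Z_s)}{P_tf(z)}=\frac14\,\E_\Q\int_0^s|u_r|^2\dd r .
\end{equation}
We shall need a weighted cost, which discounts the control spent at times much smaller than $s$:
$$J(s)=\int_0^s\sqrt{r/s}\;\dd I(r).$$

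\begin{thm}\label{TE}
Assume {\bf (A)} and {\bf (R)}, and let $0<t\le t_0$.
\begin{enumerate}
\item[$(1)$] For all $z$, all $f\in\D$ and all $s\in(0,t]$,
\begin{equation}\label{E1}
Q_s(H_s)+\Ent(Q_s|\mu_s)\le C\{N_s+H_s(z)+J(s)\}.
\end{equation}
\item[$(2)$] For every probability measure $m$ and every $g\in\D$,
\begin{equation}\label{E2}
\mu_t(\log g)\le m(\log P_tg)+C\{\Ent(m|\mu_t)+N_t\}.
\end{equation}
If $t=\gamma=1$ and $b(x)=-x$, the term $N_t$ may be omitted.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Write $\Theta(s)=N_s+H_s(z)+J(s)$. Since $J(s/2)\le\sqrt2J(s)$, we have $\Theta(s/2)\le8\Theta(s)$. For $0<r\le s$,
$$\frac1s\langle u_r,Y_r\rangle\le\frac2{\sqrt{rs}}H_s(Z_r)+\frac14\sqrt{r/s}\,|u_r|^2,\qquad \int_0^s\Big(\frac5s+\frac2{\sqrt{rs}}\Big)\dd r=9 .$$
So It\^o's formula, \eqref{LH} and Gronwall's lemma give
\begin{equation}\label{EN}
\E_\Q H_s(Z_r)\le\e^9\,\Theta(s),\qquad 0\le r\le s .
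\end{equation}

Let $\kappa=1/(8T_*)$ and $\mathscr E(s)=\Ent(Q_s|\mu_{\kappa s})$. Put $\sigma=\kappa s$, and consider \eqref{REF} with $\vv=\theta=\sigma$ and $U=V+|x|^2/(2\sigma^2)$. Its noise is $\sqrt2\,\dd B$ and its invariant measure is $\mu_\sigma$. Under $\Q$, the process $Z$ solves this equation with the additional drift
$$w_r=u_r+b(X_r)+\sigma^{-2}X_r+(\sigma^{-1}-\gamma)Y_r .$$
As $s\le t_0$, we have $|w_r|^2\le C\{|u_r|^2+\beta^2+H_s(Z_r)/s\}$. Since $I(s)-I(s/2)\le\sqrt2J(s)$, \eqref{EN} yields $\E_\Q\int_{s/2}^s|w_r|^2\dd r\le C\Theta(s)$. The interval $[s/2,s]$ consists of four intervals of length $\sigma T_*$. Applying Lemma \ref{L1}(2) below on each of them, and then \eqref{G2}, we obtain
\begin{equation}\label{REC}
\mathscr E(s)\le\frac1{16}\Ent(Q_{s/2}|\mu_{\kappa s})+C\Theta(s)\le\frac1{16}\mathscr E(s/2)+C\Theta(s).
\end{equation}

To iterate this we need a rough bound near $s=0$, whose constants may depend on all the data. Let $k_s$ be the Gaussian density of the solution started at $z$ when $V=b=\gamma=0$. By {\bf (R)}, Lemma \ref{L1}(1) and \eqref{DV}, we have $\Ent(Q_s|k_s)=O(1)$. Also $\sup k_s=O(s^{-2d})$ and $\omega_{\kappa s}=O(s^{2d})$, so that $\log(k_s/\mu_{\kappa s})\le O(1)+H_{\kappa s}$. Hence $\mathscr E(s)=O(s^{-3})$, and $16^{-n}\mathscr E(2^{-n}s)\to0$. Iterating \eqref{REC} now gives
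$$\mathscr E(s)\le C\sum_{n\ge0}16^{-n}8^n\,\Theta(s)\le C\Theta(s).$$
By \eqref{G2}, $\Ent(Q_s|\mu_s)\le\mathscr E(s)+Cd$. Together with \eqref{EN} this proves \eqref{E1}.

(2) The process $(t^{-3/2}X_{tr},t^{-1/2}Y_{tr})_{r\ge0}$ solves \eqref{SDE} with coefficients $t^{-1}V(t^{3/2}\cdot)$, $t^{1/2}b(t^{3/2}\cdot)$ and $t\gamma$. This change turns $H_t$ and $N_t$ into $H_1$ and $N_1$. So we may assume that $t=1$, $|\gamma|\le1$, $K\le1$ and $\Ent(m|\mu_1)<\infty$.

Let $\psi_r=\log P_{1-r}g$, $r_k=1-2^{1-k}$ and $m_1=m$. For an integer $\ell\ge1$ to be chosen, apply Lemma \ref{L2} below on $[r_k,r_{k+1}]$ with
$$n_k=\ell k,\qquad \vv_k=\frac{2^{-k}}{\ell kT_*}.$$
This defines $m_{k+1}$ from $m_k$. With $e_k=\Ent(m_k|\mu_1)$ we get
$$e_{k+1}\le2^{1-\ell k}4^k(\ell kT_*)^2e_k,\qquad m_{k+1}(\psi_{r_{k+1}})-m_k(\psi_{r_k})\le C\vv_k^{-4}e_k+C2^{-k}N_1 .$$
Choose a universal $\ell$ so large that $e_{k+1}\le e_k/32$ for all $k\ge1$. Then $\sum_k\vv_k^{-4}e_k\le Ce_1$. Moreover $m_k\to\mu_1$ in total variation, and $\psi_{r_k}\to\log g$ pointwise and boundedly. Summing over $k$ proves \eqref{E2}. The last assertion follows from that of Lemma \ref{L2}.
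\end{proof}

\begin{lem}\label{L1}
Let $\dd X_r=Y_r\dd r$ and $\dd Y_r=\{F(Z_r)+w_r\}\dd r+\sqrt2\,\dd B_r$ on $[s,t]$. Here $F$ is smooth with bounded derivatives of all positive orders, and $w$ is adapted with $\E\int_s^t|w_r|^2\dd r<\infty$. Let $\tilde P$ be the semigroup of the equation with $w=0$.
\begin{enumerate}
\item[$(1)$] For $g\in\D$, $\ \E\log g(Z_t)\le\E\log\tilde P_{t-s}g(Z_s)+\frac14\E\int_s^t|w_r|^2\dd r$.
\item[$(2)$] If $\tilde P$ is the semigroup of Theorem $\ref{TLL}$ with $\theta=\vv$, and $t-s=\vv T_*$, then the laws $m_r$ of $Z_r$ satisfy
$$\Ent(m_t|\nu)\le\frac12\Ent(m_s|\nu)+\frac12\,\E\int_s^t|w_r|^2\dd r .$$
\end{enumerate}
For the uncontrolled equation \eqref{REF}, $\Ent(m_{s+\vv T_*}|\nu)\le\frac12\Ent(m_s|\nu)$ holds for every $\theta>0$.
\end{lem}

\begin{proof}
The function $\psi_r=\log\tilde P_{t-r}g$ has bounded spatial derivatives. It solves $(\partial_r+\tilde L)\psi=-|\nabla_y\psi|^2$, where $\tilde L$ generates $\tilde P$. Hence the drift of $\psi_r(Z_r)$ is $\langle w,\nabla_y\psi\rangle-|\nabla_y\psi|^2\le|w|^2/4$, which gives (1). By \eqref{DV} and Theorem \ref{TLL} with $q=2$,
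$$m_s(\log R_{\vv T_*}g)\le\frac14\Ent(m_s|\nu)+\log\|R_{\vv T_*}g\|_{L^4(\nu)}\le\frac14\Ent(m_s|\nu)+\frac12\log\nu(g^2).$$
Insert this in (1) and take the supremum over $g$ in \eqref{DV} to get (2). For the last assertion, use Jensen's inequality in place of (1).
\end{proof}

The next lemma is the main step towards the lower bound. It reduces the entropy by a large factor in a short time, at a cost proportional to the entropy itself. The auxiliary variable is that of the proximal sampler \cite{LST}, and the way the lemma was iterated above is modelled on \cite{LR}.

\begin{lem}\label{L2}
Assume {\bf (A)} and {\bf (R)} with $|\gamma|,K\le1$. Let $\mu=\mu_1$, $g\in\D$ and $\psi_r=\log P_{1-r}g$. Let $\vv\in(0,1]$, let $n\ge1$ be an integer, and let $[a,a+\tau]\subset[0,1]$ with $\tau=n\vv T_*$. For every probability measure $m$ with $\Ent(m|\mu)<\infty$, there is a probability measure $m'$ such that
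\begin{align*}
\Ent(m'|\mu)&\le2^{1-n}\vv^{-2}\Ent(m|\mu),\\
m'(\psi_{a+\tau})&\le m(\psi_a)+C\vv^{-4}\Ent(m|\mu)+C\tau N_1 .
\end{align*}
If $\gamma=1$ and $b(x)=-x$, the last term may be omitted.
\end{lem}

\begin{proof}
(a) \emph{Construction.} Let $\pi\propto\e^{-V(x)-|x|^2/2}$ be the position marginal of $\mu$, and let
$$\hat\mu(\dd z,\dd\xi)=\mu(\dd z)\,\mathcal N(x,\vv^2\mathrm{Id})(\dd\xi).$$
Take $Z_a\sim m$, and let $X'\sim\pi$ be optimally coupled with $X_a$. By Talagrand's inequality for $\pi$ (see \cite{BGL}), $\E|X'-X_a|^2\le2\Ent(m|\mu)$. Put $\xi=X'+\vv G$, where $G$ is an independent standard Gaussian vector. The law $\hat m_a$ of $(Z_a,\xi)$ \emph{has the same $\xi$-marginal as $\hat\mu$}. By the chain rule and the convexity of entropy,
\begin{equation}\label{hatE}
\hat e:=\Ent(\hat m_a|\hat\mu)\le\Ent(m|\mu)+\frac{\E|X'-X_a|^2}{2\vv^2}\le2\vv^{-2}\Ent(m|\mu).
\end{equation}
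Keep $\xi$ fixed, and let $Z_r$ solve \eqref{REF} on $[a,a+\tau]$ with $\theta=1$ and potential
$$U_\xi(x)=V(x)+\frac{|x|^2}2+\frac{|x-\xi|^2}{2\vv^2}.$$
The invariant measure of this equation is the conditional law $\hat\mu(\cdot\,|\,\xi)$. So the law $\hat m_r$ of $(Z_r,\xi)$ satisfies $\Ent(\hat m_r|\hat\mu)\le\hat e$. Since the $\xi$-marginals agree, $\Ent(\hat m_r|\hat\mu)$ is the average over $\xi$ of the conditional entropies. Thus Lemma \ref{L1} gives $\Ent(\hat m_{a+\tau}|\hat\mu)\le2^{-n}\hat e$. Let $m'$ be the law of $Z_{a+\tau}$. The first assertion follows from \eqref{hatE}.

(b) \emph{The cost.} Let $S=\Delta_y-y\cdot\nabla_y$ and $A=y\cdot\nabla_x-\nabla U_\xi\cdot\nabla_y$. The generator of $Z$ is
$$A+\vv^{-1}S=L+\{v(z)+\vv^{-2}(\xi-x)\}\cdot\nabla_y+(\vv^{-1}-1)S,\qquad v(z)=(\gamma-1)y-x-b(x).$$
All time integrals below are over $[a,a+\tau]$, and functions are evaluated at $(r,Z_r)$. Put $W=\E\int|\nabla_y\psi|^2\dd r$. Since $(\partial_r+L)\psi=-|\nabla_y\psi|^2$, It\^o's formula gives
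\begin{equation}\label{ITO}
m'(\psi_{a+\tau})-m(\psi_a)=-W+\E\int\Big\{\langle v,\nabla_y\psi\rangle+\frac{\langle\xi-X,\nabla_y\psi\rangle}{\vv^2}+(\vv^{-1}-1)S\psi\Big\}\dd r .
\end{equation}
We bound the three terms in turn. First, $|v|^2\le3\beta^2+24H_1$, and $\E H_1(Z_r)\le2\hat e+3d$ by \eqref{G2}. Hence
\begin{equation}\label{T1}
\E\int\langle v,\nabla_y\psi\rangle\,\dd r\le\frac W4+C\tau(N_1+\hat e).
\end{equation}
If $\gamma=1$ and $b(x)=-x$, then $v=0$ and this term is absent.

Second, under $\hat\mu$ the vector $\xi-x$ has law $\mathcal N(0,\vv^2\mathrm{Id})$ and is independent of $z$. So $\phi=\frac12\langle\xi-x,\nabla_y\psi_r\rangle-\frac{\vv^2}8|\nabla_y\psi_r|^2$ satisfies $\hat\mu(\e^\phi)=1$. By \eqref{DV}, $\hat m_r(\phi)\le\hat e$, and therefore
\begin{equation}\label{T2}
\vv^{-2}\,\E\int\langle\xi-X,\nabla_y\psi\rangle\,\dd r\le\frac W4+2\tau\vv^{-2}\hat e .
\end{equation}

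For the third term we use forward and backward martingales, as in \cite{LZ}. Let $\E_{\rm st}$ refer to the process started from $\hat\mu$. Given $\xi$, this process is stationary, and its time reversal has generator $-A+\vv^{-1}S$. For $\varphi=-\vv\psi/2$, put
\begin{align*}
M&=\varphi_{a+\tau}(Z_{a+\tau})-\varphi_a(Z_a)-\int(\partial_r+A+\vv^{-1}S)\varphi\,\dd r,\\
M'&=\varphi_a(Z_a)-\varphi_{a+\tau}(Z_{a+\tau})-\int(-\partial_r-A+\vv^{-1}S)\varphi\,\dd r .
\end{align*}
These are the terminal values of a forward and a backward martingale. Both have bracket $\Lambda=2\vv^{-1}\int|\nabla_y\varphi|^2\dd r$. By the Cauchy--Schwarz inequality, $\E_{\rm st}\,\e^{(M+M'-\Lambda)/2}\le1$. This reads
$$\E_{\rm st}\exp\int\Big(\frac12S\psi-\frac\vv4|\nabla_y\psi|^2\Big)\dd r\le1 .$$
The law of $(Z_\cdot,\xi)$ has entropy $\hat e$ with respect to the stationary law. So the entropy inequality on path space yields $\vv^{-1}\E\int S\psi\,\dd r\le W/2+2\hat e/\vv$. Multiplying by $1-\vv\in[0,1)$, we get
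\begin{equation}\label{T3}
(\vv^{-1}-1)\,\E\int S\psi\,\dd r\le\frac W2+\frac{2\hat e}\vv .
\end{equation}
When \eqref{T1}--\eqref{T3} are inserted in \eqref{ITO}, the terms in $W$ cancel. By \eqref{hatE} the second assertion follows.
\end{proof}

\paragraph{Example 2.1} (Langevin equation) Let $U\in C^2(D)$ satisfy $\nabla^2U\ge-K$ with $K\ge0$, and tend to $\infty$ at $\partial D$. Move any chosen point of $D$ to the origin and set
\begin{equation}\label{DEC}
V(x)=U(x)-U(0)-\langle\nabla U(0),x\rangle+\frac K2|x|^2,\qquad b(x)=Kx-\nabla U(0).
\end{equation}
Then $-\nabla V+b=-\nabla U$, and {\bf (A)} holds with $\beta=|\nabla U(0)|$. This covers the potentials $(1+|x|^2)^l$ and $\exp[(1+|x|^2)^l]$ considered in \cite{GW}. It covers the lattice potential $\sum_i(x_i^2-1)^2+\sum_{i\sim j}(x_i-x_j)^2$, with $K=4$ on any finite graph. It also covers singular convex potentials, such as the one-dimensional log-gas on $\{x_1<\dots<x_d\}$ and the logarithmic barrier of a polytope.

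\section{Heat kernel estimates}

We now turn the entropy estimates into pointwise ones.

\begin{thm}\label{TK}
Assume {\bf (A)}, and let $0<t\le t_0$ and $z\in E$. Then $P_t(z,\cdot)$ has a density, and for almost every $w\in E$,
\begin{equation}\label{HK}
\frac1{\omega_t}\,\e^{-C\{N_t+H_t(z)+H_t(w)\}}\le p_t(z,w)\le\frac1{\omega_t}\,\e^{C\{N_t+H_t(z)\}-cH_t(w)} .
\end{equation}
\end{thm}

When $H_t(z)\le N_t$, the two bounds have the same form. When $V=0$, we have $\omega_t=(2\pi)^dt^{2d}$, as for Kolmogorov's kernel. The following lemma allows us to assume {\bf (R)} in the proof.

\begin{lem}\label{LA}
Assume {\bf (A)}. There are $(V_n,b_n)$ satisfying {\bf (A)} and {\bf (R)}, with the same $K$ and with $\beta_n\to\beta$, such that $V_n\to V$ pointwise, $\omega^{(n)}_t\to\omega_t$, and $P_t^{(n)}f(z)\to P_tf(z)$ for all $z\in E$ and $f\in C_b(\R^{2d})$. If $b$ is linear, one may take $b_n=b$.
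\end{lem}

\begin{proof}
The function $V^n(x)=\inf_a\{V(a)+\frac n2|x-a|^2\}$ is convex and increases to $V$. It has minimum $V^n(0)=0$, and its gradient is $n$-Lipschitz. Mollify it at scale $n^{-2}$ and subtract the tangent plane at $0$. The result $V_n$ satisfies $|V_n-V^n|\le2|x|/n$. Thus $V_n\to V$ pointwise and, by convexity, $\nabla V_n\to\nabla V$ locally uniformly in $D$. Dominated convergence gives $\omega_t^{(n)}\to\omega_t$. Let $b_n$ be obtained by cutting off $b$ outside a ball of radius $n$ and mollifying at scale $1/n$.

Drive all the equations by the same Brownian motion. The path of $Z$ on $[0,t]$ is compact in $E$, and the drift is Lipschitz near it. So Gronwall's lemma gives $Z_t^{(n)}\to Z_t$ almost surely.
\end{proof}

After integration against a nonnegative $f\in C_c(E)$, \eqref{HK} passes to this limit. So we assume {\bf (R)} for the rest of the section. Then $p_t$ is smooth by H\"ormander's theorem.

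Let $\hat P_t$ and $\hat p_t$ correspond to \eqref{SDE} with $-\gamma$ in place of $\gamma$. This change preserves {\bf (A)} and $t_0$. The stochastic flow of \eqref{SDE} has Jacobian $\e^{-\gamma dt}$. Its inverse, conjugated by $z\mapsto\bar z$, has the law of the flow with $-\gamma$. Hence
\begin{equation}\label{DU}
p_t(z,w)=\e^{\gamma dt}\,\hat p_t(\bar w,\bar z).
\end{equation}

\subsection{The upper bound}

Let $c_0=\e^{-7}$, $\theta\in(0,1]$ and $0\le r\le t\le t_0$. Put $\theta_s=\theta\e^{7(s-r)/t}$ for $s\in[0,r]$. By \eqref{LH}, the process $\exp[-\theta_sH_t(Z_s)-\beta^2s/2]$ is a supermartingale. So $P_r\e^{-\theta H_t}\le\e^{t\beta^2/2-c_0\theta H_t}$, and the same holds for $\hat P_r$. By \eqref{DU},
\begin{equation}\label{ADJ}
\int\e^{-\theta H_t(a)}p_r(a,w)\,\dd a\le\e^{N_t-c_0\theta H_t(w)} .
\end{equation}

Next, let $f\in\D$ and $\alpha>1$. By \eqref{Is}, $\log P_tf(z)=\E_\Q\log f(Z_t)-I(t)$. Lemma \ref{L1}(1), applied to $f^\alpha$ under $\Q$, then gives
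\begin{equation}\label{TR}
\alpha\log P_tf(z)\le Q_s(\log P_{t-s}f^\alpha)-(\alpha-1)I(t),\qquad 0<s\le t .
\end{equation}
We shall choose $s$, depending on $f$, so that the last term absorbs the cost in \eqref{E1}.

\begin{prp}\label{PL}
For every $\alpha>1$ there is $C_\alpha$, depending only on $\alpha$, such that for $t\le t_0$ and measurable $f\ge0$,
$$(P_tf(z))^\alpha\le\frac1{\omega_t}\,\e^{C_\alpha\{N_t+H_t(z)\}}\int f^\alpha\e^{-c_0H_t}\dd w .$$
\end{prp}

\begin{proof}
By approximation we may take $f\in\D$. Fubini's theorem gives $\int_0^tJ(s)\,\dd s/s\le2I(t)$. So for each $\delta\in(0,1)$ there is $s\in[\delta t,t]$ with $J(s)\le2I(t)/\log(1/\delta)$. Choose $\delta$, depending only on $\alpha$, such that $2C/\log(1/\delta)=\alpha-1$, where $C$ is the constant in \eqref{E1}. Then \eqref{TR}, \eqref{DV} and \eqref{E1} yield
$$\alpha\log P_tf(z)\le\log\mu_s(P_{t-s}f^\alpha)+C\{N_t+\delta^{-3}H_t(z)\}.$$
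By \eqref{G2} and \eqref{ADJ} with $\theta=1$, we have $\mu_s(P_{t-s}f^\alpha)\le\delta^{-6d}\omega_t^{-1}\e^{N_t}\int f^\alpha\e^{-c_0H_t}\dd w$.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{HK}]
Write $H,N,\omega$ for the quantities at time $t/2$, and let $k(a)=p_{t/2}(a,w)$. Apply Proposition \ref{PL} to $\hat P$ with $\alpha=2$. By duality in $L^2$ and \eqref{DU}, it gives the first of the bounds
$$\int k^2\,\dd a\le\omega^{-1}\e^{C_1\{N+H(w)\}},\qquad \int k\,\e^{-c_0H}\dd a\le\e^{N-c_0^2H(w)},$$
with a universal $C_1$. The second is \eqref{ADJ}. Fix a universal $\alpha\in(1,2)$ with $(\alpha-1)C_1\le(2-\alpha)c_0^2/2$. By H\"older's inequality,
$$\int k^\alpha\e^{-c_0H}\le\Big(\int k\,\e^{-c_0H}\Big)^{2-\alpha}\Big(\int k^2\Big)^{\alpha-1}\le\omega^{1-\alpha}\e^{CN-cH(w)} .$$
Since $p_t(z,w)=P_{t/2}k(z)$, Proposition \ref{PL} gives $p_t(z,w)^\alpha\le\omega^{-\alpha}\e^{C\{N+H(z)\}-cH(w)}$. We return from $t/2$ to $t$ by \eqref{G1}.
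\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of the lower bound in \eqref{HK}]
Let $s=t/4$ and $m=P_s(z,\cdot)$. By \eqref{E1} with $f=1$, we have $\Ent(m|\mu_s)\le C\{N_s+H_s(z)\}$. By Jensen's inequality, $m(\log P_sg)\le\log P_{2s}g(z)$. So \eqref{E2} and \eqref{DV} give the $G$-bound
\begin{equation}\label{GB}
\Ent(\mu_s|P_{2s}(z,\cdot))\le C\{N_s+H_s(z)\}.
\end{equation}
The same holds for $\hat P$. Put $h(a)=p_{2s}(z,a)/\mu_s(a)$ and $\hat h(a)=\hat p_{2s}(\bar w,\bar a)/\mu_s(a)$. By \eqref{DU} and Jensen's inequality,
$$p_t(z,w)\ge\e^{-d}\int h(a)\hat h(a)\mu_s(a)\,\mu_s(\dd a)\ge\exp\big[-d+\mu_s(\log h)+\mu_s(\log\hat h)+\mu_s(\log\mu_s)\big].$$
Since $\mu_s$ is even in $y$, \eqref{GB} bounds $-\mu_s(\log h)$ by $C\{N_s+H_s(z)\}$, and $-\mu_s(\log\hat h)$ by $C\{N_s+H_s(w)\}$. Finally, $\mu_s(\log\mu_s)\ge-\log\omega_s-3d$ by \eqref{G2}. We conclude by \eqref{G1}.
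\end{proof}

\section{Harnack inequalities and applications}

\subsection{Harnack inequalities under (A)}

\begin{thm}\label{TH}
Assume {\bf (A)}. Let $z,z'\in E$, and let $f\ge0$ be bounded and measurable.
\begin{enumerate}
\item[$(1)$] For $0<s<t\le t_0$ and $r=s\wedge(t-s)$,
$$P_sf(z)\le P_tf(z')\Big(\frac ts\Big)^{6d}\exp\big[C\{N_t+H_r(z)+H_r(z')\}\big].$$
\item[$(2)$] For $t>0$, $\alpha>1$ and $r=t\wedge t_0$,
$$(P_tf(z))^\alpha\le P_tf^\alpha(z')\exp\Big[CN_r+C\Big(\frac\alpha{\alpha-1}\Big)^C\{H_r(z)+H_r(z')\}\Big].$$
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\kappa=1\wedge(c/C)$, with the constants of \eqref{HK}. Put $\sigma=\kappa r$ and $\tau=\sigma+t-s\in[r,t]$. By \eqref{G1},
$$cH_\sigma\ge CH_r\ge CH_\tau,\qquad \omega_\tau/\omega_\sigma\le(2t/(\kappa s))^{6d}.$$
So \eqref{HK} gives, almost everywhere,
$$p_\sigma(z,\cdot)\le p_\tau(z',\cdot)\,(t/s)^{6d}\,\e^{C\{N_t+H_r(z)+H_r(z')\}} .$$
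Integrate this against $P_{s-\sigma}f$.

(2) By the semigroup property and Jensen's inequality, we may assume $t\le t_0$. By Lemma \ref{LA} and approximation of $f$, we may also assume {\bf (R)} and $f\in\D$. Put $G(s)=N_t+H_s(z)+H_s(z')$, which is nonincreasing in $s$. The lower bound in \eqref{HK} and \eqref{E1} give, with a universal $C_1\ge2$,
\begin{equation}\label{KL}
\Ent(Q_s|P_s(\zeta,\cdot))\le C_1\{G(s)+J(s)\},\qquad \zeta\in\{z,z'\},\ s\in(0,t].
\end{equation}

For $\zeta=z$ the left side is $I(s)$, so we can use Widman's hole-filling argument \cite{Wid}. Let $\eta=(2C_1)^{-2}$. Since $J(s)\le I(s)-(1-\sqrt\eta)I(\eta s)$, \eqref{KL} implies
$$I(\eta s)\le\vartheta I(s)+2G(s),\qquad \vartheta=\frac{C_1-1}{C_1-1/2}\in(0,1).$$
Hence $I(\eta^kt)\le\vartheta^kI(t)+CG(\eta^kt)$ for all $k\ge0$. Let $k\ge0$ be the least integer with $C_1\vartheta^k\le\alpha-1$, and let $s=\eta^kt$. Then $(t/s)^3\le C(\alpha/(\alpha-1))^C$. Since $J\le I$, \eqref{KL} with $\zeta=z'$ gives
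$$\Ent(Q_s|P_s(z',\cdot))\le CG(s)+(\alpha-1)I(t).$$
By \eqref{DV}, $Q_s(\log P_{t-s}f^\alpha)\le\Ent(Q_s|P_s(z',\cdot))+\log P_tf^\alpha(z')$. Inserting this in \eqref{TR}, we find
$$\alpha\log P_tf(z)\le\log P_tf^\alpha(z')+CG(s).$$
The claim follows from \eqref{G1}.
\end{proof}

For the Langevin equation the origin can be eliminated from the statement.

\begin{cor}\label{CH}
Let $U$ be as in Example $2.1$, and let $\Phi_t$ be given by \eqref{Phi}. Then \eqref{I2} holds for $t\le t_0$. Moreover, for $0<s<t\le t_0$ and $r=s\wedge(t-s)$,
$$P_sf(z)\le P_tf(z')\Big(\frac ts\Big)^{6d}\exp\big[C\{d+t|\nabla U(x)|^2+\Phi_r(z,z')\}\big].$$
\end{cor}

\begin{proof}
Translate so that $x=0$, and use \eqref{DEC}. By convexity,
$$V(x')\le\langle\nabla V(x'),x'\rangle\le|\nabla U(x')-\nabla U(0)|\,|x'|+K|x'|^2 .$$
Hence $r\beta^2+H_r(z)+H_r(z')\le C\Phi_r(z,z')$ for $r\le t_0$. Apply Theorem \ref{TH}.
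\end{proof}

\subsection{The dimension cannot be removed}

Suppose that $(P_tf(z))^\alpha\le\e^\Psi P_tf^\alpha(z')$ for all $f\ge0$. By duality, the R\'enyi divergence of order $\alpha/(\alpha-1)$ of the two kernels is at most $\Psi$. Therefore $\Ent(P_t(z,\cdot)|P_t(z',\cdot))\le\Psi$. In particular, Theorem \ref{TH} contains a log-Harnack inequality. The next result shows that even this weaker inequality must involve the dimension.

\begin{prp}\label{PS}
Let $b=0$ and $\gamma=0$.
\begin{enumerate}
\item[$(1)$] For every $\vv\in(0,1)$ there are $d$ and a smooth convex $V\ge V(0)=0$ on $\R^d$ with the following property. The points $z_\pm=(\pm\vv e_1,0)$ satisfy $H_1(z_\pm)\le\vv^2$ and $\Phi_1(z_+,z_-)\le6\vv^2$, while
$$P_1(z_+,\{y_1<0\})\ge1-\vv,\qquad P_1(z_-,\{y_1<0\})\le\vv .$$
\item[$(2)$] For every $R>0$ there is $c_R>0$ such that, in arbitrarily large dimensions $d$, some smooth convex $V\ge V(0)=0$ and some points $z,z'$ with zero velocity satisfy
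$$\Ent(P_1(z,\cdot)|P_1(z',\cdot))\ge c_Rd+R\{H_1(z)+H_1(z')+\Phi_1(z,z')\}.$$
\end{enumerate}
\end{prp}

By (1), no estimate $\|\nabla P_1f\|_\infty\le C\|f\|_\infty$, and no modulus of continuity, holds uniformly over convex potentials in all dimensions. In the example, many coordinates act together as a clock. The clock switches on a strong force in the first coordinate before the noise has had time to act there.

\begin{proof}
(1) Fix $M\ge1$ with $\PP(B^1_1<M/2)>1-\vv$. Let $s\in(0,1/4)$ be small and put $a=M/s$. Choose a smooth $G\ge\vv/2$ on $[0,\infty)$ such that $k(t):=G(2t^3/3)$ equals $\vv/2$ on $[s,2s]$, and equals $a^2$ outside $[s/2,3s]$. For $(q,\xi)\in\R\times\R^n$ let
$$V(q,\xi)=a\sqrt{q^2+G(|\xi|^2/n)^2}-a^3+\frac\lambda n|\xi|^2,\qquad \lambda=a\sup_{r\ge0}\{|G'(r)|+2r|G''(r)|\}.$$
The function $(q,g)\mapsto\sqrt{q^2+g^2}$ is convex, and its $g$-derivative lies in $[0,1]$ for $g>0$. The Hessian of $\xi\mapsto aG(|\xi|^2/n)$ is at least $-2\lambda/n$. So $V$ is convex. It vanishes at $0$ together with its gradient. Also $V(\pm\vv,0)\le\vv^2/(2a)$ and $|\nabla V(\pm\vv,0)|\le\vv/a$. This gives the bounds on $H_1$ and $\Phi_1$.

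Start at $z_+$ and let $n\to\infty$. Since $|\nabla_\xi V|\le4\lambda|\xi|/n$, Gronwall's lemma and the law of large numbers show that $|\xi_t|^2/n\to2t^3/3$, uniformly on $[0,1]$, in probability. The force on $q$ is Lipschitz in $(q,G)$ for $G\ge\vv/2$. Hence the first coordinate and its velocity converge in probability to the solution of
$$\dd q_t=v_t\,\dd t,\qquad \dd v_t=-\frac{a\,q_t}{\sqrt{q_t^2+k(t)^2}}\,\dd t+\sqrt2\,\dd B^1_t,\qquad (q_0,v_0)=(\vv,0).$$

Now let $s\to0$ along a fixed Brownian path. The force is bounded by $a$, so on $[0,3s]$ we have $|q_t-\vv|\le5Ms+5s\sup_{[0,1]}|B^1|$. For small $s$ it follows that $q_t\ge\vv/2$ there. Thus the force is nonpositive on $[0,3s]$, and at most $-a/\sqrt2$ on $[s,2s]$. Consequently
$$-3M\le v_{3s}-\sqrt2B^1_{3s}\le-M/\sqrt2 .$$
On $[3s,1]$ the force is bounded by $|q_t|/a$, so by Gronwall's lemma its contribution tends to $0$. Therefore $\limsup_{s\to0}v_1\le\sqrt2(B^1_1-M/2)$. Taking first $s$ small and then $n$ large gives $P_1(z_+,\{y_1<0\})>1-\vv$. The bound for $z_-$ follows from the symmetry $q\mapsto-q$.

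(2) Take $\vv\le1/4$ with $8R\vv^2\le1/4$, and let $d_0$ be the dimension given by (1). By Pinsker's inequality, the relative entropy of the two kernels in (1) is at least $1/2$. The entropy, $H_1$ and $\Phi_1$ are all additive over products. So the product of $j$ copies has the required property, with $d=jd_0$ and $c_R=1/(4d_0)$.
\end{proof}

\subsection{Pointwise convergence to equilibrium}

For strongly convex potentials, the estimates of \cite{Lu,LL} give convergence at the accelerated rate $\sqrt\rho$ once the entropy or a R\'enyi divergence is finite. We can now start from a point, and obtain convergence of the density itself, with no dependence on the smoothness of the potential.

\begin{cor}\label{CC}
Let $U\in C^2(D)$ tend to $\infty$ at $\partial D$, with $\nabla^2U\ge\rho>0$ and $U\ge U(0)=0$. Let $H=U(x)+|y|^2/2$, and let $\mu\propto\e^{-H}$ be the Gibbs probability measure. Let $p_t$ be the transition density of
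$$\dd X_t=Y_t\,\dd t,\qquad \dd Y_t=-\{\nabla U(X_t)+\sqrt\rho\,Y_t\}\,\dd t+(4\rho)^{1/4}\dd B_t .$$
Then for $t\ge C/\sqrt\rho$, every $z\in E$ and almost every $w\in E$,
$$\Big|\log\frac{p_t(z,w)}{\mu(w)}\Big|\le C\e^{-c\sqrt\rho\,t}\{d+H(z)+H(w)\}.$$
\end{cor}

\begin{proof}
By scaling we may take $\rho=1$. Then {\bf (A)} holds with $V=U-|x|^2/2$, $b(x)=-x$ and $\gamma=1$, and we have $H_1=H$ and $\mu_1=\mu$. By Lemma \ref{LA} we may assume {\bf (R)}. Let $k_t(z,w)=p_t(z,w)/\mu(w)$ and $\Lambda(z)=d+H(z)$. Norms below are taken with respect to $\mu$. Since $k_t(z,w)=k_t(\bar w,\bar z)$,
\begin{equation}\label{CK}
k_{2t}(z,w)=\int k_t(z,a)\,k_t(\bar w,\bar a)\,\mu(\dd a).
\end{equation}
Let $\delta\in(0,1/2]$ be a universal value of $c$ in \eqref{HK}. Then $k_1(z,\cdot)\le\e^{C\Lambda(z)+(1-\delta)H}$, and \eqref{G1} gives $\mu(k_1(z,\cdot)^{1+\delta})\le\e^{C\Lambda(z)}$. As $\mu(k_1(z,\cdot))=1$, H\"older's inequality yields
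$$\log\|k_1(z,\cdot)\|_q\le C(q-1)\Lambda(z),\qquad 1<q\le1+\delta .$$
Take $q=1+3^{-n}$, and apply Theorem \ref{TLL} $n$ times to the adjoint semigroup. Since that semigroup also contracts $L^2(\mu)$, we get
$$\log\|k_t(z,\cdot)\|_2\le C\e^{-ct}\Lambda(z),\qquad t\ge C .$$
The upper bound now follows from \eqref{CK} and the Cauchy--Schwarz inequality. Next, the last assertion of Theorem \ref{TE}, used as in the proof of \eqref{GB}, gives
$$\Ent(\mu|P_{t+1}(z,\cdot))\le C\Ent(P_t(z,\cdot)|\mu)\le2C\log\|k_t(z,\cdot)\|_2 .$$
The lower bound follows from \eqref{CK} and Jensen's inequality.
\end{proof}

\paragraph{Remark 4.1}
\begin{enumerate}
\item[(I)] The potential energy in Theorem \ref{TH} is necessary, as is the dimension. Let $V(x)=\lambda^2|x|^2/2$, $b=0$ and $\gamma=0$. In the coordinates $(\lambda x,y)$ the deterministic flow is a rotation, and the covariance at time $1$ is at most $2\,\mathrm{Id}$. Hence $\Ent(P_1(z,\cdot)|P_1(0,\cdot))\ge\frac12\{V(x)+|y|^2/2\}$.
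\item[(II)] Let $D_0$ be any open convex set containing $0$. The estimates hold uniformly for the penalizations $V_n=n\operatorname{dist}(\cdot,D_0)^2$. They are therefore inherited by every weak limit of the kernels, which describes motion in a container with hard walls. The constants do not depend on the shape or the regularity of the container.
\item[(III)] We have not computed the universal constants, and we do not expect the power of $\alpha/(\alpha-1)$ in Theorem \ref{TH} to be optimal. When $H_t(z)$ is much larger than $N_t$, the two sides of \eqref{HK} no longer match.
\end{enumerate}

\end{document}
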